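\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dA}{\delta_{\mathrm{Ap}}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\arccosh}{\operatorname{arccosh}}

\title{The Schottky--Burnside Problem in Genus Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how large the limit set of a classical Schottky group of genus two can be: the supremum of the Hausdorff dimensions is the dimension $1.3056\ldots$ of the Apollonian gasket. Among all groups with a fundamental polyhedron bounded by four disjoint planes, this value is attained only when the limit set is the gasket itself. The proof rests on a monotonicity theorem for groups generated by inversions in disjoint spheres, which holds for any number of spheres in any dimension.
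\end{abstract}

\maketitle

\section{Introduction}

Schottky \cite{Sch} and Burnside \cite{Bur} raised the question of the exponents for which the Poincar\'e series of a classical Schottky group converges (the terminology is recalled in \S\ref{sec:prelims}). In modern language, this asks how large the Hausdorff dimension of the limit set can be. Burnside expected it never to exceed $1$. Myrberg \cite{Myr} disproved this, and Akaza \cite{Ak1,Ak2} showed that a fundamental domain bounded by just four circles can give dimension above $1$; see also \cite{Yam}. In the other direction, Doyle \cite{Doy} proved the conjecture of Phillips--Sarnak \cite{PS} that the dimension stays below a universal constant less than $2$. To our knowledge, the sharp bound has not been determined in any genus $g\ge2$. Here we find it in genus two. Let
\[
\dA=1.3056867\ldots
\]
denote the Hausdorff dimension of the Apollonian gasket \cite{McM1,VW}.

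\begin{theorem}[Sharp Dimension Bound in Genus Two]\label{thm:main}
The limit set of a classical Schottky group of genus two has Hausdorff dimension strictly less than $\dA$. Every number in $(0,\dA)$ is the dimension of such a limit set.
\end{theorem}

This gives the optimal exponent of convergence, and the optimal constant in Doyle's theorem, for these groups.

\begin{corollary}\label{cor:main}
Let $\G$ be a classical Schottky group of genus two. Then its Poincar\'e series converges for all $s\ge\dA$, and the bottom of the Laplace spectrum of $\G\backslash\bH^3$ satisfies
\[
\lambda_0(\G)>\dA(2-\dA)=0.9065\ldots.
\]
Neither constant can be improved.
\end{corollary}

In particular, a Schottky group of genus two whose limit set has dimension at least $\dA$ is not classical on any set of generators.

The gasket is well known to be the limit set of a two-generator group which pairs four mutually tangent circles \cite[Chapter 7]{MSW}, so the substance of Theorem \ref{thm:main} is the upper bound. We prove that bound for a larger class of groups, in which the circles may touch, and may be paired with themselves as in Akaza's example. We also settle the case of equality.

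\begin{theorem}\label{thm:four}
Let $\G<\Isom(\bH^3)$ be a discrete group having as a fundamental polyhedron the common exterior of four disjoint open half-spaces. Then the limit set of $\G$ has Hausdorff dimension at most $\dA$. Equality holds if and only if the limit set is an Apollonian gasket, and then the four boundary circles are mutually tangent.
\end{theorem}

Behind both theorems is the following comparison. To a configuration $\cB$ of disjoint round balls we attach the inversive distances $a_{ij}\ge1$ between the balls, and the group $W_\cB$ generated by inversions in their boundaries. We write $\delta(W_\cB)$ for the critical exponent of this group.

\begin{theorem}\label{thm:mono}
Let $m\ge3$. Let $\cB$ and $\cB'$ be configurations of $m$ disjoint open round balls, in spheres of possibly different dimensions, with inversive distances $a_{ij}$ and $b_{ij}$ respectively. If $a_{ij}\ge b_{ij}$ for all $i\neq j$, then
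\[
\delta(W_\cB)\le\delta(W_{\cB'}),
\]
with equality if and only if $a_{ij}=b_{ij}$ for all $i\ne j$. In particular, among all configurations of $m$ balls in all dimensions, the exponent is largest exactly when the balls are mutually tangent.
\end{theorem}

Theorem \ref{thm:four} is obtained in two steps. First, as in \cite{PS,Doy}, we cut $\G\backslash\bH^3$ open along the faces of the polyhedron and impose Neumann conditions there. This forgets how the faces were paired, and replaces $\G$ by the group generated by reflections in them. Second, Theorem \ref{thm:mono} compares this reflection group with the one for four mutually tangent circles, which is the Apollonian group.

The second step cannot be done by enlarging the disks, since four disjoint disks are in general not contained in four mutually tangent ones. Instead we express orbit distances as norms of products of nonnegative matrices, whose entries increase with the inversive distances. This refines the familiar positivity of roots in a Coxeter group; a related monotonicity, for spectral radii of Coxeter elements, appears in work of McMullen \cite{McM2}.

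For genus $g\ge3$ the same two steps give an upper bound, but $2g$ circles in the plane cannot be mutually tangent, and we do not determine the supremum in that case. We collect background in \S\ref{sec:prelims} and prove the theorems in \S\ref{sec:pfs}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Schottky Groups and Reflection Groups}

We use the hyperboloid model of $\bH^{n+1}$, inside $\R^{n+2}$ with a form $\langle\cdot,\cdot\rangle$ of signature $(n+1,1)$, so that $\cosh d(x,y)=-\langle x,y\rangle$. An open round ball in $\bS^n=\partial\bH^{n+1}$ lies at infinity of a half-space $\{x:\langle x,v\rangle<0\}$, for a unique vector $v$ with $\langle v,v\rangle=1$.

A \emph{configuration} is a family $\cB=(B_1,\dots,B_m)$ of $m\ge3$ pairwise disjoint open round balls. With $v_1,\dots,v_m$ the corresponding vectors, its \emph{inversive distances} are
\[
a_{ij}:=-\langle v_i,v_j\rangle\qquad(i\ne j).
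\]
These are at least $1$, and $a_{ij}=1$ exactly when $B_i$ and $B_j$ are tangent. The hyperplanes $v_i^\perp$ and $v_j^\perp$ are at distance $\arccosh a_{ij}$. The \emph{polyhedron} of the configuration is
\[
P_\cB:=\{x\in\bH^{n+1}:\langle x,v_i\rangle\ge0\text{ for all }i\}.
\]
We call $P_\cB$ a \emph{fundamental polyhedron} for a discrete group $\G$ if the translates $\gamma P_\cB$, $\gamma\in\G$, have disjoint interiors and form a locally finite cover of $\bH^{n+1}$. Such a group is finitely generated, nonelementary, and geometrically finite \cite{Bow}.

Two kinds of examples concern us. The first is the group $W_\cB$ generated by the reflections
\[
R_ix=x-2\langle x,v_i\rangle v_i .
\]
It has $P_\cB$ as a fundamental polyhedron, and is the free product of $m$ groups of order two \cite{Vin}. We identify its elements $w=R_{i_1}\cdots R_{i_k}$ with \emph{reduced words} $i_1\cdots i_k$, meaning words in which adjacent letters differ, and write $|w|=k$. Four mutually tangent disks in $\bS^2$ are unique up to M\"obius transformations. Their reflection group is the \emph{Apollonian group}, and its limit set is the Apollonian gasket \cite{GLMWY}.

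For the second, let $B_1,\dots,B_{2g}\subset\bS^2$ be disks with disjoint closures. For $1\le i\le g$, let $\gamma_i$ be an orientation-preserving M\"obius map taking the exterior of $B_{2i-1}$ onto $B_{2i}$. The group generated by the $\gamma_i$ is a \emph{classical Schottky group of genus $g$}. It too has $P_\cB$ as a fundamental polyhedron.

\subsection{Spectral Theory}

The \emph{Poincar\'e series} of a discrete group $\G<\Isom(\bH^{n+1})$ is $\sum_{\gamma\in\G}e^{-s\,d(x,\gamma x)}$. Its abscissa of convergence does not depend on $x$, and is the \emph{critical exponent} $\delta(\G)$. Let $\lambda_0(\G)$ be the bottom of the spectrum of the (positive) Laplacian on $L^2(\G\backslash\bH^{n+1})$.

We use the following results of Patterson--Sullivan theory \cite{Pat,Sul1,Sul2,Sul3}; see also \cite{LP,DOP}. Assume that $\G$ is finitely generated, nonelementary and geometrically finite, with limit set $\Lambda$ and exponent $\delta$. (Torsion and orientation-reversing elements are handled by passing to a subgroup of finite index.)

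\begin{itemize}
\item[(F1)] The exponent $\delta$ is positive and equals the Hausdorff dimension of $\Lambda$. The Poincar\'e series diverges at $s=\delta$.
\item[(F2)] Fix $x\in\bH^{n+1}$ and give $\bS^n$ the visual metric from $x$. There is a probability measure $\mu_\G$ with support $\Lambda$ such that
\[
\mu_\G(\gamma E)=\int_E|\gamma'|^\delta\,d\mu_\G
\]
for all $\gamma\in\G$ and all Borel sets $E\subset\bS^n$.
\item[(F3)] If $\delta\le n/2$, then $\lambda_0(\G)=n^2/4$. If $\delta>n/2$, then $\lambda_0(\G)=\delta(n-\delta)$ is a simple $L^2$ eigenvalue. Its eigenfunction $\phi_\G$ is the integral against $\mu_\G$ of the $\delta$-th power of the Poisson kernel.
\end{itemize}

When $\delta>n/2$, the measure $\mu_\G$ is the weak limit of the restrictions of $\phi_\G$ to large spheres about $x$, suitably normalized. So the function $\phi_\G$ on $\bH^{n+1}$ determines $\Lambda$.

\subsection{Neumann Conditions}

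For $P=P_\cB$, the bottom of the Neumann spectrum is
\begin{equation}\label{eq:Ray}
\lambda_0^N(P):=\inf_{0\ne f\in H^1(P)}\frac{\int_P|\nabla f|^2\,dV}{\int_P f^2\,dV}.
\end{equation}
By density, it suffices here to take restrictions of functions in $C_c^\infty(\bH^{n+1})$. The following observation goes back to Phillips--Sarnak \cite{PS}.

\begin{lemma}\label{lem:Neumann}
We have $\lambda_0(W_\cB)=\lambda_0^N(P_\cB)$. If $P_\cB$ is a fundamental polyhedron for $\G$, then $\lambda_0(\G)\ge\lambda_0^N(P_\cB)$, and consequently
\[
\delta(\G)\le\max\{n/2,\ \delta(W_\cB)\}.
\]
\end{lemma}

\begin{proof}
The number $\lambda_0(\G)$ is the infimum of the quotient in \eqref{eq:Ray} over those $f\in H^1(P_\cB)$ which extend to $\G$-invariant functions in $H^1_{\mathrm{loc}}(\bH^{n+1})$. Hence it is at least $\lambda_0^N(P_\cB)$. For $\G=W_\cB$ every $f$ extends, by even reflection, and we have equality. The last claim follows from (F3), because $s(n-s)$ is strictly decreasing for $s\ge n/2$.
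\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:four} and \ref{thm:mono}}\label{sec:pfs}

\subsection{Orbit Distances and Nonnegative Matrices}

Let $\cB$ be a configuration with inversive distances $a=(a_{ij})$. For $i\ne j$, define an $m\times m$ matrix $T^a_{ij}$ by declaring that $z'=T^a_{ij}z$ is given by
\begin{equation}\label{eq:T}
\begin{aligned}
z'_j&=z_i+z_j,\\
z'_i&=(2a_{ij}-2)\,z_i+(2a_{ij}-1)\,z_j,\\
z'_l&=2a_{jl}\,z_i+(2a_{jl}-1)\,z_j+z_l\qquad(l\ne i,j).
\end{aligned}
\end{equation}
Since all inversive distances are at least $1$, every entry of $T^a_{ij}$ is nonnegative. Every entry is also a nondecreasing function of $a$. For a nonempty reduced word $w=i_1\cdots i_k$, put
\[
T^a(w):=T^a_{i_{k-1}i_k}\cdots T^a_{i_2i_3}T^a_{i_1i_2},
\]
which is the identity if $k=1$. Inequalities between matrices are meant entrywise, and $\|\cdot\|$ denotes the sum of the entries of a nonnegative matrix or vector.

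\begin{lemma}\label{lem:dist}
Fix $x$ in the interior of $P_\cB$. Then for every nonempty reduced word $w$,
\[
d(x,wx)=\log\|T^a(w)\|+O(1),
\]
where the implied constant depends only on $\cB$ and $x$.
\end{lemma}

\begin{proof}
Let $w=i_1\cdots i_k$. Set $x_0=x$ and $x_h=R_{i_h}x_{h-1}$, so that $x_k=w^{-1}x$ and $d(x,wx)=d(x,x_k)$.

Write $p_l(y)=\langle y,v_l\rangle$. The reflection $R_j$ acts on these functions by
\begin{equation}\label{eq:refl}
p_j(R_jy)=-p_j(y),\qquad p_l(R_jy)=p_l(y)+2a_{jl}\,p_j(y)\quad(l\ne j).
\end{equation}
For $h\ge1$, with $i=i_h$, define a vector $z^{(h)}\in\R^m$ by
\[
z^{(h)}_i=-p_i(x_h),\qquad z^{(h)}_l=p_l(x_h)+p_i(x_h)\quad(l\ne i).
\]
Abbreviate $z=z^{(h)}$, $z'=z^{(h+1)}$ and $j=i_{h+1}$. Then $p_i(x_h)=-z_i$, and $p_l(x_h)=z_i+z_l$ for $l\neq i$. By \eqref{eq:refl},
\[
z'_j=p_j(x_h),\qquad z'_l=p_l(x_h)+(2a_{jl}-1)\,p_j(x_h)\quad(l\ne j).
\]
Substituting gives exactly \eqref{eq:T}. Hence $z^{(k)}=T^a(w)z^{(1)}$. The vector $z^{(1)}$ has entries $p_{i_1}(x)$ and $p_l(x)+(2a_{i_1l}-1)p_{i_1}(x)$, so it is one of $m$ fixed vectors with strictly positive entries. It follows that every $z^{(h)}$ is nonnegative, and that
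\begin{equation}\label{eq:zT}
\|z^{(k)}\|\asymp\|T^a(w)\|.
\end{equation}

Next put $q_h=p_{i_h}(x_{h-1})=z^{(h)}_{i_h}\ge0$, so that
\[
x_k=x-2\sum_{h=1}^kq_hv_{i_h}.
\]
Pair this identity with $-x$, and then with $v:=v_1+\dots+v_m$, to get
\begin{align*}
\cosh d(x,x_k)&=1+2\sum_{h=1}^k q_h\,p_{i_h}(x),\\
\langle x_k,v\rangle&=\langle x,v\rangle+2\sum_{h=1}^kq_h\Big(\sum_{l\ne i_h}a_{i_hl}-1\Big).
\end{align*}
The numbers $\langle x,v\rangle$ and $p_i(x)$ are positive, and $\sum_{l\ne i}a_{il}-1\ge m-2\ge1$. So both right-hand sides are $\asymp1+\sum_h q_h$, and therefore $\cosh d(x,x_k)\asymp\langle x_k,v\rangle$. Finally,
\[
\langle x_k,v\rangle=\sum_lp_l(x_k)=(m-2)\,z^{(k)}_{i_k}+\sum_{l\ne i_k}z^{(k)}_l\asymp\|z^{(k)}\|.
\]
Together with \eqref{eq:zT}, this proves the lemma.
\end{proof}

Lemma \ref{lem:dist} already yields the weak inequality in Theorem \ref{thm:mono}. For strictness we need a word along which a definite factor is gained.

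\begin{lemma}\label{lem:gain}
Suppose that $a_{ij}\ge b_{ij}\ge1$ for all $i\ne j$, and that $a\ne b$. Then there are a reduced word $u$ and a number $\kappa>1$ such that $T^a(u)\ge\kappa\,T^b(u)$.
\end{lemma}

\begin{proof}
We first claim that $T^b(i_1\cdots i_k)$ has strictly positive entries whenever every letter occurs among $i_3,\dots,i_k$. By \eqref{eq:T}, the $j$-th column of $T^b_{ij}$ is strictly positive, and for $l\ne i,j$ so are its entries in positions $(l,l)$ and $(l,i)$. In particular, $T^b_{ij}$ preserves strict positivity of vectors.

Apply the factors of $T^b(i_1\cdots i_k)$ one at a time to a standard basis vector $e_l$. If $l\ne i_1$, the $l$-th coordinate stays positive until we reach the first factor of the form $T^b_{il}$. That factor makes all coordinates positive, and they remain so. If $l=i_1$, the first factor creates a positive coordinate with index outside $\{i_1,i_2\}$, and the same reasoning applies to that index. This proves the claim.

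Now relabel so that $a_{12}>b_{12}$. Then $T^a_{12}\ge T^b_{12}+E$, where $E$ is a nonzero nonnegative matrix. By the claim, there are reduced words $u'$ ending in $1$ and $u''$ beginning with $2$ for which $T^b(u')$ and $T^b(u'')$ are strictly positive. For $u=u'u''$ we have
\[
T^a(u)=T^a(u'')\,T^a_{12}\,T^a(u')\ge T^b(u)+T^b(u'')\,E\,T^b(u').
\]
The last term is strictly positive, so it is at least $(\kappa-1)T^b(u)$ for some $\kappa>1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mono}}

Call a set of nonempty reduced words \emph{prefix-free} if none of its members is a proper initial segment of another. We need a standard consequence of (F2), analogous to Kraft's inequality.

\begin{lemma}\label{lem:Kraft}
Let $\cB$ be a configuration, let $\delta=\delta(W_\cB)$, and fix $x\in\bH^{n+1}$. There is a constant $C$ such that for every prefix-free set $\cS$,
\[
\sum_{w\in\cS}e^{-\delta\,d(x,wx)}\le C.
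\]
\end{lemma}

\begin{proof}
Let $\mu$ be the measure from (F2), and put $E_i=\bS^n\setminus\overline{B_i}$. Then $\mu(E_i)>0$. Otherwise the limit set would lie in $\overline{B_i}$, and hence, being invariant under each $R_j$, in every $\overline{B_j}$. This is impossible, since no point lies in the closures of three disjoint open round balls.

For $w=i_1\cdots i_k$, let $B_w:=wE_{i_k}=R_{i_1}\cdots R_{i_{k-1}}B_{i_k}$. The balls $B_{wj}=wB_j$, for $j\ne i_k$, are pairwise disjoint and contained in $B_w$. So the balls $B_w$, $w\in\cS$, are pairwise disjoint. Since $|w'|\ge e^{-d(x,wx)}$ everywhere on $\bS^n$, (F2) gives
\[
\mu(B_w)\ge e^{-\delta\,d(x,wx)}\min_i\mu(E_i).
\]
Summing over $w\in\cS$ proves the lemma.
\end{proof}

We turn to the theorem. Choose base points in the interiors of $P_\cB$ and $P_{\cB'}$, and write $d_a(w)$ and $d_b(w)$ for the distances by which a word $w$ moves them. If $a=b$, then $d_a=d_b+O(1)$ by Lemma \ref{lem:dist}, and the two exponents agree.

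So assume $a\ne b$. Take $u$ and $\kappa$ from Lemma \ref{lem:gain}, and set $s=\delta(W_{\cB'})>0$. For $k\ge1$, let $\cS_k$ be the set of reduced words which end in $u$ and contain exactly $k$ occurrences of $u$ as a block of consecutive letters, overlaps allowed. Each $\cS_k$ is prefix-free.

A word $w\in\cS_k$ contains at least $k/|u|$ pairwise disjoint occurrences of $u$. Use Lemma \ref{lem:gain} on each of these, and $T^a_{ij}\ge T^b_{ij}$ on all remaining factors. This gives $T^a(w)\ge\kappa^{k/|u|}\,T^b(w)$, and so by Lemma \ref{lem:dist},
\[
d_a(w)\ge d_b(w)+\frac{k}{|u|}\log\kappa-O(1).
\]
Applying Lemma \ref{lem:Kraft} to $\cB'$, we conclude that
\begin{equation}\label{eq:conv}
\sum_{w\text{ ending in }u}e^{-s\,d_a(w)}
\ \ll\ \sum_{k\ge1}\kappa^{-sk/|u|}\sum_{w\in\cS_k}e^{-s\,d_b(w)}
\ \ll\ \sum_{k\ge1}\kappa^{-sk/|u|}<\infty.
\end{equation}

Since $m\ge3$, for any reduced word $w$ we can choose a letter $c$ such that $wcu$ is reduced. The map $w\mapsto wcu$ is injective, and $d_a(wcu)\le d_a(w)+O(1)$ by the triangle inequality. Thus \eqref{eq:conv} shows that the whole Poincar\'e series of $W_\cB$ converges at $s$. By (F1), it diverges at $\delta(W_\cB)$. Therefore $\delta(W_\cB)<s$.

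For the last assertion, note that there are $m$ mutually tangent balls in $\bS^{m-2}$, namely equal caps centered at the vertices of a regular simplex. We may take these as $\cB'$, with all $b_{ij}=1$. \qed

\subsection{Proof of Theorem \ref{thm:four}}

Let $\cB$ be the configuration of the four disks at infinity, and write $P=P_\cB$ and $W=W_\cB$. Theorem \ref{thm:mono}, with $\cB'$ consisting of four mutually tangent disks, gives $\delta(W)\le\dA$. Equality holds only if the disks of $\cB$ are mutually tangent. Since $\dA>1$, Lemma \ref{lem:Neumann} gives
\[
\delta(\G)\le\max\{1,\ \delta(W)\}\le\dA .
\]
By (F1), this is the stated bound.

Suppose now that $\delta(\G)=\dA$. Then also $\delta(W)=\dA$, so the disks are mutually tangent and $W$ is the Apollonian group. Moreover $\lambda_0(\G)=\lambda_0(W)=\lambda_0^N(P)$. Hence the restriction of $\phi_\G$ to $P$ attains the infimum in \eqref{eq:Ray}. Its extension by even reflection then minimizes the Rayleigh quotient for $W$, and by (F3) it is a multiple of $\phi_W$.

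So $\phi_\G$ and $\phi_W$ are proportional on $P$. Both are real analytic, and thus they are proportional on all of $\bH^3$. As these functions determine the limit sets, $\G$ has the same limit set as $W$, namely the gasket. The converse is immediate. \qed

\subsection{Proof of Theorem \ref{thm:main}}

The four circles defining a classical Schottky group of genus two are not tangent. So the strict upper bound follows from Theorem \ref{thm:four}, and it remains to realize all smaller positive values.

Work in the ball model, with center $o$. Let $\cB_\theta=(B_1,\dots,B_4)$ consist of the caps of angular radius $\theta$ about the vertices of an inscribed regular tetrahedron, where
\[
0<\theta\le\theta_0:=\tfrac12\arccos(-\tfrac13).
\]
Denote its polyhedron and reflection group by $P_\theta$ and $W_\theta$. All its inversive distances are equal to
\[
a(\theta)=\frac{\cos^2\theta+1/3}{\sin^2\theta},
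\]
which decreases from $\infty$ to $a(\theta_0)=1$.

Let $\sigma_{ij}$ be the reflection symmetry of the tetrahedron which exchanges the $i$-th and $j$-th vertices. For $\theta<\theta_0$, the maps $\sigma_{12}R_1$ and $\sigma_{34}R_3$ preserve orientation, and take the exteriors of $B_1$ and $B_3$ onto $B_2$ and $B_4$, respectively. They therefore generate a classical Schottky group $\G_\theta$ of genus two.

The symmetries of the tetrahedron normalize $W_\theta$ and preserve $o$ and $P_\theta$. So for each $\gamma\in\G_\theta$ there is $w\in W_\theta$ with $\gamma P_\theta=wP_\theta$ and $\gamma o=wo$. Both groups have $P_\theta$ as a fundamental polyhedron, so $\gamma\mapsto w$ is a bijection, and the two Poincar\'e series at $o$ coincide. Put
\[
\delta(\theta):=\delta(\G_\theta)=\delta(W_\theta).
\]
We claim that $\delta(\theta)$ is continuous on $(0,\theta_0)$, with limit $0$ at the left endpoint and limit $\dA$ at the right.

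The geodesic from $o$ to $wo$ crosses $|w|$ nested planes, and consecutive ones are at distance $\arccosh a(\theta)$. Hence
\begin{equation}\label{eq:lin}
d(o,wo)\ge(|w|-1)\arccosh a(\theta).
\end{equation}
There are $4\cdot3^{k-1}$ reduced words of length $k$. It follows that $\delta(\theta)\le\log3/\arccosh a(\theta)$, which tends to $0$ as $\theta\to0$.

Next fix $\theta<\theta_0$ and $\varepsilon>0$. For $\theta'$ close to $\theta$, the matrices \eqref{eq:T} for $\theta$ and $\theta'$ have the same zero entries, and their other entries agree up to factors between $e^{-\varepsilon}$ and $e^{\varepsilon}$. By Lemma \ref{lem:dist}, the two distances attached to a word $w$ then differ by at most $\varepsilon|w|+O(1)$. By \eqref{eq:lin}, this is a relative error of $O(\varepsilon)$, apart from an additive constant. This proves continuity.

Finally, as $\theta\uparrow\theta_0$ the polyhedra $P_\theta$ decrease to $P_{\theta_0}$. So for each $f\in C_c^\infty(\bH^3)$, the two integrals in \eqref{eq:Ray} over $P_\theta$ converge to those over $P_{\theta_0}$. With Lemma \ref{lem:Neumann}, this gives
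\[
\limsup_{\theta\uparrow\theta_0}\lambda_0(W_\theta)\le\lambda_0^N(P_{\theta_0})=\dA(2-\dA)<1 .
\]
By (F3), $\liminf_{\theta\uparrow\theta_0}\delta(\theta)\ge\dA$. We already know that $\delta(\theta)<\dA$, so the claim is proved. By the intermediate value theorem, $\delta(\theta)$ takes every value in $(0,\dA)$. This completes the proof of Theorem \ref{thm:main}, and Corollary \ref{cor:main} follows from it by (F1) and (F3). \qed

\end{document}
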